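\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\Diff{{\rm Diff}}
\def\Ham{{\rm Ham}}
\def\id{{\rm id}}
\def\R{{\mathbb R}}

\title[$C^0$-rigidity of symplectic homeomorphisms]{Gromov's alternative, local approximation, and \\ $C^0$-rigidity of symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\thispagestyle{plain}

\begin{abstract}
We prove that on every symplectic manifold, the homeomorphisms that are locally $C^0$-limits of symplectic embeddings form a $C^0$-closed group.
Such a homeomorphism is the limit of a single sequence of symplectic embeddings near every null-homotopic compact set.
It therefore obeys the non-squeezing theorem at all scales, and the local and global definitions of a symplectic homeomorphism agree on $\R^{2n}$, with or without compact supports.
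As in Gromov's alternative, everything rests on one construction in a Darboux chart.
\end{abstract}

\maketitle

\section{Introduction and main results} \label{sec:intro}
Let $(W,\omega)$ and $(W',\omega')$ be symplectic manifolds of dimension $2n$ without boundary.
Unless stated otherwise, convergence of maps means uniform convergence on compact subsets.
We write $B(r)$ for the open ball of radius $r$ about the origin of $(\R^{2n},\omega_0)$, and $Z(R)$ for the product of an open symplectic disk of radius $R$ with $\R^{2n-2}$.

The subject of $C^0$-symplectic topology begins with the following two facts.

\begin{thm}[Non-squeezing and $C^0$-rigidity \cite{gromov85, eliashberg87, gromov86}] \label{thm:classical}
The ball $B(r)$ embeds symplectically into $Z(R)$ only when $r \le R$.
A smooth embedding of an open subset of $W$ into $W'$ that is a limit of symplectic embeddings is itself symplectic.
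\end{thm}

The second statement suggests calling a homeomorphism symplectic if it is a limit of symplectic maps, and two definitions of this kind are in use.
The \emph{global} one, due to Oh and M\"uller \cite{ohmuller}, asks for one sequence of symplectic diffeomorphisms that converges on the whole manifold.
The \emph{local} one, used by Buhovsky and Opshtein \cite{bo}, asks for such a sequence near each point.
More precisely, we call a continuous map $f \colon W \to W'$ \emph{locally symplectic} if every point has a neighborhood on which $f$ is injective and is a limit of symplectic embeddings.
No compatibility is required between the sequences at different points.

Each definition has an evident advantage.
The local one yields a pseudogroup, so it is the one that defines topological symplectic manifolds, and it suffices for local statements such as coisotropic rigidity \cite{hls}.
The global one yields a closed group whose elements inherit the non-squeezing theorem.
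For a locally symplectic homeomorphism, however, Theorem~\ref{thm:classical} applies directly only to balls whose size depends on the map, and along a convergent sequence this size may tend to zero.

This leaves three basic questions.
Is a limit of locally symplectic homeomorphisms locally symplectic?
Can a locally symplectic homeomorphism squeeze a large ball?
Do the two definitions agree, at least on $\R^{2n}$?
In dimension two the answers follow from the smoothing of area preserving homeomorphisms \cite{oh}.
To our knowledge all three questions have been open in higher dimensions, even on $\R^4$.
A similar question about small and large ellipsoids arises for capacity preserving maps, cf.\ \cite[Section~12.2]{ms}.
We answer the three questions in all dimensions, beginning with the first.

\begin{thm}[$C^0$-rigidity of symplectic homeomorphisms] \label{thm:rigidity}
Suppose a sequence of locally symplectic homeomorphisms $h_j \colon W \to W'$ converges to a homeomorphism $h$.
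Then $h$ is locally symplectic, and if $h$ is a diffeomorphism, then $h^* \omega' = \omega$.
In particular, the locally symplectic homeomorphisms of any symplectic manifold form a closed subgroup of its homeomorphism group.
\end{thm}

The reason is that the existence of an approximating sequence near a compact set has nothing to do with the symplectic size of that set.
It is a matter of homotopy theory.

\begin{thm}[From local to global approximation] \label{thm:homotopy}
Let $h \colon W \to W'$ be injective and locally symplectic, and let $K \subset W$ be compact.
Suppose the inclusion of $K$ is homotopic in $W$ to a map into an open set on which $h$ is a limit of symplectic embeddings.
Then $h$ is a limit of symplectic embeddings on a neighborhood of $K$.
This holds in particular whenever the inclusion of $K$ is null-homotopic, and thus for every $K$ if $W$ is contractible.
\end{thm}

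\begin{thm}[The two definitions agree on $\R^{2n}$] \label{thm:euclidean}
Let $h$ be a locally symplectic homeomorphism of $(\R^{2n},\omega_0)$.
\begin{enumerate}
\item[(a)] There is a sequence of compactly supported Hamiltonian diffeomorphisms that converges to $h$ uniformly on compact subsets.
\item[(b)] If $h$ is the identity outside $B(a)$, and $b > a$, then $h$ is the uniform limit on all of $\R^{2n}$ of time-one maps of Hamiltonians supported in $\overline{B}(b)$.
\end{enumerate}
\end{thm}

By part (b), a locally symplectic homeomorphism of any $W$ that has compact support in a symplectically embedded open ball is a uniform limit of Hamiltonian diffeomorphisms.

The second question is answered by the next corollary.
To state it, recall that a capacity $c$ is \emph{inner regular} if $c(U)$ is the supremum of its values on the relatively compact open subsets of $U$.
For an open set $U \subset \R^{2n}$ and a homomorphism $\tau \colon H^1(U,\R) \to H^1(T^n,\R)$, the \emph{shape} $I(U,\tau)$ of \cite{eliashberg91} consists of the classes $[\ell^* \lambda]$, where $d\lambda = \omega_0$, and $\ell \colon T^n \to U$ is a Lagrangian embedding with $\ell^* = \tau$.

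\begin{cor}[Topological invariance of non-squeezing, capacities, and shape] \label{cor:invariants}
\leavevmode
\begin{enumerate}
\item[(a)] An injective locally symplectic map $B(r) \to Z(R)$ exists only when $r \le R$.
\item[(b)] Let $W$ be connected and $h \colon W \to W'$ be a locally symplectic homeomorphism.
A finite disjoint union of compact convex subsets of $\R^{2n}$ embeds symplectically into $W$ if and only if it embeds into $W'$.
In particular, $W$ and $W'$ have the same Gromov width.
\item[(c)] If $h$ is a locally symplectic homeomorphism of $\R^{2n}$ and $U$ is open, then $c(h(U)) = c(U)$ for every inner regular capacity, and $I(h(U), \tau \circ h^*) = I(U,\tau)$.
\item[(d)] Gromov's exotic symplectic structures on $\R^{2n}$, $n \ge 2$, which contain a closed exact Lagrangian submanifold, admit no injective locally symplectic map into $(\R^{2n},\omega_0)$.
\end{enumerate}
\end{cor}

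Our strategy has a parallel in the proof of $C^0$-rigidity of contact diffeomorphisms by M\"uller and Spaeth \cite{muellerspaeth}.
They use Gromov's alternative to reduce a statement about all manifolds to a single local construction, and section~\ref{sec:alternative} describes the analogy.
Section~\ref{sec:approximations} sets up the language, section~\ref{sec:extension} contains the construction, and the theorems are proved in section~\ref{sec:rigidity}.

The obvious approach would be to cut off the difference between two local approximations without losing $C^0$-control.
Results of that type exist on surfaces, see \cite{serraille} and the references there, but we know of no such cut-off in general.
We extend the difference instead of cutting it off.
The formula that does this is modeled on the wrapping constructions for homeomorphisms in \cite{edwardskirby, siebenmann}, and the use of immersions in section~\ref{sec:rigidity} is borrowed from the torus trick.
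The point of our version is that all auxiliary maps can be chosen Hamiltonian.

We do not know whether the hypothesis on $K$ in Theorem~\ref{thm:homotopy} can be dropped.
In particular, we do not decide whether every locally symplectic homeomorphism of a closed manifold is a global limit.

\section{Gromov's alternative} \label{sec:alternative}
This section describes an analogy, and no later proof depends on it.

\begin{thm}[{Gromov's maximality theorem \cite[Section~3.4.4]{gromov86}}] \label{thm:maximality}
Let $(W,\omega)$ be closed and connected.
If a group of volume preserving diffeomorphisms contains $\Ham(W,\omega)$ and one element $\psi$ with $\psi^* \omega \neq \pm \omega$, then it contains every volume preserving diffeomorphism with zero flux.
\end{thm}

Apply this to the group of diffeomorphisms that are limits of locally symplectic homeomorphisms.
Either all of its elements preserve $\omega$ up to sign, or it contains a diffeomorphism that squeezes a ball inside a Darboux chart.
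Following \cite{muellerspaeth}, one would exclude the second case by means of an invariant, such as a capacity or the shape, evaluated on one fixed domain in that chart.
What is missing is an approximating sequence on a domain of fixed size.

Our construction of one can be described in similar terms.
Fix a locally symplectic homeomorphism $h$, and consider the collection of open sets on which $h$ can be approximated.
One expects this collection to be invariant under Hamiltonian isotopies, but these never make a ball larger.
In analogy with Theorem~\ref{thm:maximality}, one additional operation, carried out in a Darboux chart, already forces invariance under far more general isotopies.

The proof of that theorem produces new maps as products in which $\psi$ alternates with symplectic diffeomorphisms.
For us the role of $\psi$ is played by the difference $g$ of two approximations of $h$, which is $C^0$-small and is defined on a half-ball.
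A single conjugate of $g$ cannot be defined on a domain of larger volume.
A product of three conjugates can, because its factors cancel in pairs where they cease to be defined.
This is the additional operation (Lemma~\ref{lem:extension}), and Proposition~\ref{pro:collar} is the maximality statement that it implies.

\section{Approximations} \label{sec:approximations}
It is convenient to allow immersions, and to let their domains vary.
Let $U \subset W$ be open and $f \colon U \to W'$ be continuous.
An \emph{approximation of $f$ on $U$} is a sequence $\varphi = (\varphi_k)$ of symplectic immersions from open subsets of $W$ to $W'$ with the following property:
every compact set $C \subset U$ lies in the domain of $\varphi_k$ for large $k$, and $\varphi_k \to f$ uniformly on $C$.
If an approximation exists, we say $f$ is \emph{approximable} on $U$.
Two approximations \emph{agree} on an open set $V$ if on each compact subset of $V$ they coincide for large $k$.
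We freely shrink the domains of the $\varphi_k$, as long as the defining property persists.
Distances in $W'$ refer to an auxiliary Riemannian metric.

\begin{lem} \label{lem:calculus}
Approximations have the following properties.
\begin{enumerate}
\item[(i)] If $\varphi$ approximates $f$ on $U$, and $\psi$ approximates $f'$ on an open set containing $f(U)$, then $\psi \circ \varphi = (\psi_k \circ \varphi_k)$ approximates $f' \circ f$ on $U$.
\item[(ii)] If $f$ is injective and $\varphi$ approximates $f$ on $U$, then after shrinking domains the $\varphi_k$ are embeddings, and $\varphi^{-1} = (\varphi_k^{-1})$ approximates $f^{-1}$ on the open set $f(U)$.
\item[(iii)] Suppose $U$ is a finite union of open sets $U^i$, and $\varphi^i$ are approximations of $f$ on $U^i$ that agree on the pairwise intersections.
Then there is an approximation of $f$ on $U$ that agrees with $\varphi^i$ on $U^i$ for each $i$.
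\item[(iv)] Suppose $U$ is the union of open sets $U^1 \subset U^2 \subset \cdots$, and $\varphi^j$ are approximations of $f$ on $U^j$ that all agree with $\varphi^1$ on an open set $V \subset U^1$.
Then there is an approximation of $f$ on $U$ that agrees with $\varphi^1$ on $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the uniform continuity of $f'$ on compact sets.

For (ii), note that $f$ is an open map by invariance of domain.
Given $x \in U$, choose a small closed coordinate ball $D \subset U$ about $x$ whose image lies in a chart of $W'$, and a closed ball $E$ about $f(x)$ that is contained in the interior of $f(D)$.
For large $k$, the linear homotopy between $f$ and $\varphi_k$ on $\partial D$ misses $E$.
Hence $\varphi_k|_D$ has degree $\pm 1$ over each point of $E$.
Since $\varphi_k$ is an orientation preserving local diffeomorphism, each point of $E$ has exactly one preimage in $D$.

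Now let $V$ be open with compact closure in $U$.
Suppose $\varphi_k(x_k) = \varphi_k(x_k')$ for distinct points $x_k, x_k' \in V$ and infinitely many $k$.
As $f$ is injective, along a subsequence both points converge to the same $x \in U$, and this contradicts the previous paragraph.
Thus $\varphi_k|_V$ is injective for large $k$, and we may shrink the domains to an exhaustion of $U$ by such sets.
A compact set $C \subset f(V)$ is covered by finitely many balls $E$ as above with $D \subset V$, so $C \subset \varphi_k(V)$ for large $k$.
For $y \in C$, the distance between $f(\varphi_k^{-1}(y))$ and $y$ is then at most the distance between $f$ and $\varphi_k$ on $V$.
Uniform continuity of $f^{-1}$ on $f(\overline{V})$ completes the proof of (ii).

The last two parts are diagonal arguments.
For (iii), exhaust each $U^i$ by increasing open sets $V_j^i$ with compact closure in $U^i$.
There are $k_1 < k_2 < \cdots$ such that for $k \ge k_j$ the maps $\varphi_k^i|_{V_j^i}$ are defined, are $1/j$-close to $f$, and coincide on overlaps.
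For $k_j \le k < k_{j+1}$, let $\varphi_k$ be their union.

For (iv), choose increasing compact sets $C_j \subset U^j$ and $C_j' \subset V$ whose interiors exhaust $U$ and $V$, respectively.
Choose $k_1 < k_2 < \cdots$ such that for $k \ge k_j$ the map $\varphi_k^j$ is defined and $1/j$-close to $f$ on $C_j$, and equals $\varphi_k^1$ on $C_j'$.
Put $\varphi_k = \varphi_k^j$ for $k_j \le k < k_{j+1}$.
\end{proof}

By (i) and (ii), compositions and inverses of locally symplectic homeomorphisms are locally symplectic.

\section{The extension lemma} \label{sec:extension}
Write points of $\R^{2n}$ as $x = (q,p,z) \in \R \times \R \times \R^{2n-2}$, so that $\omega_0 = dq \wedge dp + \omega_z$.
Hamiltonian vector fields are defined by $\iota_{X_H} \omega_0 = dH$, and so the $q$-component of $X_H$ is $\partial H / \partial p$.
Let $P(r) = B(r) \cap \{ q < 0 \}$ denote the open half-ball.

\begin{lem}[Extension lemma] \label{lem:extension}
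There is a constant $\delta \in (0,1)$ with the following property.
For every $r > 0$ and every approximation $g$ of the identity on $P(5r)$, there is an approximation $\tilde{g}$ of the identity on $P(5r) \cup B(\delta r)$ that agrees with $g$ on $P(5r) \setminus \overline{B}(3r)$.
\end{lem}

\begin{proof}
Conjugation by a dilation preserves symplectic maps, so we may assume $r = 1$.
Choose a smooth non-decreasing function $\chi \colon \R \to [0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[4,\infty)$, and let
	\[ G(x) = - p \, \chi(|x|^2). \]
The vector field $X_G$ vanishes on $B(1)$ and equals $-\partial_q$ outside $B(2)$, so it is bounded and complete.
Along its flow
	\[ \dot{q} = - \chi(|x|^2) - 2 p^2 \chi'(|x|^2) \le 0. \]
Choose $\delta \in (0,1)$ so that trajectories of duration $\delta$ have length less than $1$.
Let $\rho$ be the time-$\delta$ map of $X_G$, and let $\sigma(q,p,z) = (q - \delta,p,z)$.
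These are symplectic diffeomorphisms of $\R^{2n}$, and
\begin{equation} \label{eqn:rho}
	\rho = \id \ \text{ on } B(1), \qquad \rho = \sigma \ \text{ on } \{ |x| > 3 \}.
\end{equation}
Neither of them increases $q$, and both move points by less than $1$.
Therefore
	\[ \rho(P(4)) \subset P(5), \qquad \sigma \big( P(4) \cup B(\delta) \big) \subset P(5). \]
By Lemma~\ref{lem:calculus}(i), the conjugate $u = \sigma^{-1} \circ g \circ \sigma$ approximates the identity on $P(4) \cup B(\delta)$, and $v = \rho^{-1} \circ g \circ \rho$ approximates the identity on $P(4)$.
By Lemma~\ref{lem:calculus}(ii), so does $v^{-1}$.
We claim that the three approximations of the identity
\begin{equation} \label{eqn:formula}
	\tilde{g} = \begin{cases}
	g & \text{on } P(5) \setminus \overline{B}(3), \\
	g \circ v^{-1} \circ u & \text{on } P(4), \\
	u & \text{on } B(\delta)
	\end{cases}
\end{equation}
agree on the intersections of their domains.
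The first and the third domain are disjoint.

Let $C$ be a compact subset of $P(4) \setminus \overline{B}(3)$.
For large $k$ and all $x \in C$, both $x$ and $u_k(x)$ lie in $\{ |x| > 3 \}$.
Then \eqref{eqn:rho} gives
	\[ \rho(u_k(x)) = \sigma(u_k(x)) = g_k(\sigma(x)) = g_k(\rho(x)), \]
that is, $u_k(x) = v_k(x)$.
Hence $g_k \circ v_k^{-1} \circ u_k = g_k$ on $C$.

Next let $C$ be a compact subset of $P(4) \cap B(\delta) = P(\delta)$.
For large $k$ and all $x \in C$, the point $y = v_k^{-1}(u_k(x))$ and its image $g_k(y)$ lie in $B(1)$, where $\rho$ is the identity.
Hence $g_k(y) = v_k(y) = u_k(x)$, that is, $g_k \circ v_k^{-1} \circ u_k = u_k$ on $C$.

This proves the claim, and Lemma~\ref{lem:calculus}(iii) yields $\tilde{g}$.
\end{proof}

We now transplant this operation into an arbitrary symplectic manifold $X$ of dimension $2n$.

\begin{lem} \label{lem:move}
Let $f \colon X \to W'$ be continuous, and let $\varphi$ approximate $f$ on an open set $U$.
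Let $e \colon B(5r) \to X$ be a symplectic embedding with $e^{-1}(U) = P(5r)$, and suppose $f$ is injective and approximable on the image of $e$.
Then $f$ has an approximation on $U \cup e(B(\delta r))$ that agrees with $\varphi$ on $U \setminus e(\overline{B}(3r))$.
\end{lem}

\begin{proof}
Let $\psi$ approximate $f \circ e$ on $B(5r)$.
By Lemma~\ref{lem:calculus}(i) and (ii), $g = \psi^{-1} \circ \varphi \circ e$ approximates the identity on $P(5r)$.
Let $\tilde{g}$ be given by Lemma~\ref{lem:extension}.
Then $\psi \circ \tilde{g} \circ e^{-1}$ approximates $f$ on $e(P(5r) \cup B(\delta r))$, and it agrees with $\varphi$ on $e(P(5r) \setminus \overline{B}(3r))$.
The latter set is the intersection of $e(P(5r) \cup B(\delta r))$ with $U \setminus e(\overline{B}(3r))$.
Thus the two approximations can be glued by Lemma~\ref{lem:calculus}(iii).
\end{proof}

To apply this lemma repeatedly, we need Darboux charts that flatten a given hypersurface and persist under small perturbations of it.
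They are supplied by the usual flow box construction.

\begin{lem} \label{lem:charts}
\leavevmode
\begin{enumerate}
\item[(i)] If $F$ is a smooth function on $X$ with $F(x) = 0$ and $dF(x) \neq 0$, then there is a Darboux chart $e$ with $e(0) = x$ and $F \circ e = q$.
\item[(ii)] Let $F^s$ be a smooth family of functions on $B(6r)$ with $F^0 = q$.
For small $s$ there are symplectic embeddings $e^s \colon B(5r) \to B(6r)$ with $F^s \circ e^s = q$, and they converge uniformly to the inclusion as $s \to 0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a function $F$ on a ball in $\R^{2n}$ with Hamiltonian flow $\phi_F^t$, put
	\[ e(q,p,z) = \phi_F^{-p} \big( w(q,z), 0, z \big), \qquad \text{where } F(w(q,z),0,z) = q. \]
For (i), we start from a Darboux chart centered at $x$ in which $dF(0) = dq$.
Then $e$ is defined near the origin, and $de(0) = \id$.
For (ii), note that $e = \id$ when $F = q$.
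Hence for $F = F^s$ and small $s$, the map $e$ is defined and $C^1$-close to the inclusion on $\overline{B}(5r)$, and so it is an embedding there.

In both cases $F \circ e = q$, and consequently $\iota_{\partial_p} e^* \omega_0 = - dq = \iota_{\partial_p} \omega_0$.
The closed form $e^* \omega_0 - \omega_0$ is therefore the pull-back of its restriction to $\{ p = 0 \}$.
That restriction vanishes, because both forms restrict to $\omega_z$.
\end{proof}

\begin{pro}[Approximations extend across collars] \label{pro:collar}
Let $f \colon X \to W'$ be locally symplectic, and let $F \colon X \to \R$ be a smooth proper function without critical values in $[0,\infty)$.
Suppose $\varphi$ approximates $f$ on $\{ F < 0 \}$, and let $c_0 < 0$.
Then $f$ has an approximation on all of $X$ that agrees with $\varphi$ on $\{ F < c_0 \}$.
\end{pro}

\begin{proof}
Let $S$ be the set of $c \in [0,\infty]$ such that $f$ has an approximation on $\{ F < c \}$ that agrees with $\varphi$ on $\{ F < c_0 \}$.
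This is an interval containing $0$, and it contains its supremum by Lemma~\ref{lem:calculus}(iv).
It remains to show that a finite $c \in S$ is not the maximum of $S$.

The level set $\Sigma = \{ F = c \}$ is compact and regular.
By Lemma~\ref{lem:charts}(i), there are finitely many Darboux charts $e_i \colon B(6r_i) \to \{ F > c_0 \}$, $1 \le i \le m$, with the following properties:
$F \circ e_i = c + q$, the map $f$ is injective and approximable on the image of $e_i$, and the sets $e_i(B(\delta r_i / 3))$ cover $\Sigma$.
Choose smooth functions $b_i \ge 0$ on $X$ that are supported in $e_i(B(\delta r_i / 2))$ and positive on $e_i(B(\delta r_i / 3))$.
For $s > 0$ and $0 \le i \le m$, put
	\[ F_i^s = F - c - s (b_1 + \cdots + b_i), \qquad U_i = \{ F_i^s < 0 \}. \]
Apply Lemma~\ref{lem:charts}(ii) to each of the $m$ families $F_{i-1}^s \circ e_i$.
For one sufficiently small $s$, we obtain symplectic embeddings $e_i' \colon B(5r_i) \to e_i(B(6r_i))$ such that $F_{i-1}^s \circ e_i' = q$, and such that $e_i'(B(\delta r_i))$ contains the support of $b_i$.
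Consequently
	\[ (e_i')^{-1}(U_{i-1}) = P(5r_i), \qquad U_i \subset U_{i-1} \cup e_i'(B(\delta r_i)). \]
Starting from $U_0 = \{ F < c \}$, we apply Lemma~\ref{lem:move} a total of $m$ times, and restrict to $U_i$ after the $i$-th step.
The result is an approximation of $f$ on $U_m$.
It agrees with $\varphi$ on $\{ F < c_0 \}$, because none of the charts meets that set.

Since $b_1 + \cdots + b_m > 0$ on $\Sigma$, the open set $U_m$ contains $\{ F \le c \}$.
As $F$ is proper, $U_m$ contains $\{ F < c' \}$ for some $c' > c$, and thus $c' \in S$.
\end{proof}

\section{$C^0$-rigidity of symplectic homeomorphisms} \label{sec:rigidity}
In this section we pass from collars to homotopies, and then deduce the results of the introduction.
We use the following classical theorem, where immersions carry the compact-open $C^1$-topology.

\begin{thm}[Immersions of open manifolds \cite{phillips}] \label{thm:immersion}
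Let $X$ and $Y$ be manifolds of the same dimension, and suppose $X$ has no compact component.
Then taking the differential is a weak homotopy equivalence from the space of immersions $X \to Y$ to the space of fiberwise bijective bundle maps $TX \to TY$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
Let $U$ be the open set in the hypothesis.
Since $W$ is an absolute neighborhood retract, the given homotopy extends to a neighborhood of $K$, again starting at the inclusion and ending in $U$.
Inside this neighborhood choose a compact codimension zero submanifold $N$ with $K$ in its interior.
If $N$ has a closed component, then the end of the homotopy is a self-map of degree one of that component, and is therefore onto.
Such a component lies in $U$ and needs no further attention, so we assume there is none.

Let $X$ be the interior of $N$.
A collar of $\partial N$ provides a proper function $F \colon X \to \R$ that is bounded below and has no critical values in $[0,\infty)$.
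The homotopy is covered by a homotopy of fiberwise bijective bundle maps $TX \to TW$ that starts at the inclusion and ends with a map into $TU$.
Apply Theorem~\ref{thm:immersion}, first with $Y = U$ and then with $Y = W$.
We obtain a path of immersions $i_t \colon X \to W$, $0 \le t \le 1$, such that $i_0$ is the inclusion and $i_1(X) \subset U$.

Equip $X$ with the symplectic form $\omega_t = i_t^* \omega$.
Then $f_t = h \circ i_t \colon (X,\omega_t) \to W'$ is locally symplectic.
Let $T$ be the set of $t$ for which $f_t$ is approximable on $X$.
Since $h$ is approximable on $U$, we have $1 \in T$.

Fix a Riemannian metric on $X$.
By the inverse function theorem and the compactness of $\{ F \le 0 \} \times [0,1]$, there are $\eta, \epsilon > 0$ with the following property.
Whenever $F(x) \le 0$ and $|t - t'| < \epsilon$, the map $i_t$ is injective on the open $\eta$-ball about $x$, and the image of that ball contains $i_{t'}(x)$.
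Let $e(x)$ be the preimage of $i_{t'}(x)$ in this ball.
By uniqueness, $e$ is locally the composition of $i_{t'}$ with a local inverse of $i_t$.
Hence
	\[ e \colon (\{ F < 0 \}, \omega_{t'}) \to (X,\omega_t) \]
is a symplectic immersion, and $f_{t'} = f_t \circ e$ on its domain.
If $t \in T$, then $f_{t'}$ is approximable on $\{ F < 0 \}$ by Lemma~\ref{lem:calculus}(i), and $t' \in T$ by Proposition~\ref{pro:collar}.

After finitely many such steps we find $0 \in T$, that is, $h$ is approximable on $X$.
By Lemma~\ref{lem:calculus}(ii), the approximating maps are eventually embeddings on any relatively compact neighborhood of $K$ in $X$.

Finally, if the inclusion of $K$ is homotopic to a constant map, we may take for $U$ a small neighborhood of the value of that map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Given a point of $W$, let $K$ be a closed coordinate ball about it.
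By Theorem~\ref{thm:homotopy}, for each $j$ there is a symplectic embedding $\varphi_j$ of a neighborhood of this same ball that is $1/j$-close to $h_j$ on $K$.
Then $\varphi_j \to h$ uniformly on $K$, so $h$ is locally symplectic.
If $h$ is a diffeomorphism, it is symplectic by Theorem~\ref{thm:classical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclidean}]
By Theorem~\ref{thm:homotopy}, for each $j$ there is a symplectic embedding of a neighborhood of $\overline{B}(j)$ that is $1/j$-close to $h$ on $\overline{B}(j)$.
By the extension after restriction principle \cite{ekelandhofer}, every symplectic embedding of a neighborhood of a closed ball into $\R^{2n}$ coincides on that ball with a compactly supported Hamiltonian diffeomorphism.
This proves (a).

For (b), we extend approximations inward, and fill in the last small ball by rescaling.
Choose $a' \in (a,b)$, and let $X = \R^{2n} \setminus \{ 0 \}$ and $F(x) = \log (a / |x|)$.
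On $\{ F < 0 \} = \{ |x| > a \}$, the constant sequence $\id$ approximates $h$.
By Proposition~\ref{pro:collar}, $h$ has an approximation $(\varphi_k)$ on $X$ that agrees with the identity on $\{ |x| > a' \}$.

Fix $\epsilon \in (0,1)$, and choose $r \in (0,a/2)$ so that $|h(x) - h(0)| < \epsilon$ for $|x| \le 2r$.
By Lemma~\ref{lem:calculus}(ii), for large $k$ the map $\varphi_k$ is an embedding of $\{ r < |x| < b + 2 \}$ that is $\epsilon$-close to $h$ and equals the identity where $|x| \ge b$.
It sends the points with $|x| < b$ into $B(b+1)$, and hence into $B(b)$ by injectivity.
Extending it by the identity, we obtain a symplectic embedding $\varphi$ of $E = \{ |x| > r \}$ that is $\epsilon$-close to $h$.

Consider the symplectic embeddings
	\[ \varphi^s \colon E \to \R^{2n}, \qquad \varphi^s(x) = s \, \varphi(x/s), \qquad r/b \le s \le 1. \]
Each of them is the identity where $|x| \ge sb$.
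In particular, $\varphi^{r/b}$ is the inclusion, while $\varphi^1 = \varphi$.
The $1$-form $\omega_0(\partial_s \varphi^s, d\varphi^s (\cdot))$ on $E$ is closed and vanishes where $|x| \ge b$.
By radial integration it has a primitive $H_s$ that also vanishes there.
Let $\kappa$ be a smooth function on $E$ that equals $0$ for $|x| \le 4r/3$ and $1$ for $|x| \ge 5r/3$.
Extended by zero, $(\kappa H_s) \circ (\varphi^s)^{-1}$ is a smooth Hamiltonian supported in $\overline{B}(b)$.
Its flow $\Phi$ from time $r/b$ to time $1$ equals $\varphi$ on $\{ |x| \ge 2r \}$, and so it is $\epsilon$-close to $h$ there.

On the sphere $|x| = 2r$ we thus have $|\Phi(x) - h(0)| < 2\epsilon$.
Since $\Phi$ is an open map, the function $|\Phi - h(0)|$ has no local maximum, and the same bound holds on $B(2r)$.
Therefore $|\Phi - h| < 3\epsilon$ on all of $\R^{2n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:invariants}]
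For (a), apply Theorem~\ref{thm:homotopy} with $W = B(r)$ and $W' = Z(R)$.
It gives a symplectic embedding of $B(r')$ into $Z(R)$ for every $r' < r$, so $r \le R$ by Theorem~\ref{thm:classical}.

For (b), the image $K$ of such an embedding is a finite disjoint union of contractible compact sets, and so its inclusion into the connected manifold $W$ is null-homotopic.
By Theorem~\ref{thm:homotopy}, a neighborhood of $K$ embeds symplectically into $W'$.
The converse follows by using $h^{-1}$.

For (c), let $\Phi_j \to h$ be as in Theorem~\ref{thm:euclidean}(a).
Every relatively compact open subset of $U$ is mapped into $h(U)$ by $\Phi_j$ for large $j$, so that $c(U) \le c(h(U))$.
If $\ell \colon T^n \to U$ is a Lagrangian embedding, then for large $j$ the Lagrangian embedding $\Phi_j \circ \ell$ lies in $h(U)$ and is homotopic there to $h \circ \ell$.
Moreover $[(\Phi_j \circ \ell)^* \lambda] = [\ell^* \lambda]$, because $\Phi_j^* \lambda - \lambda$ is exact.
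Thus $I(U,\tau) \subset I(h(U), \tau \circ h^*)$.
The reverse inequality and inclusion follow by using $h^{-1}$.

For (d), let $K$ be a closed smooth ball that contains the exact Lagrangian submanifold in its interior.
Given a map as in the statement, Theorem~\ref{thm:homotopy} provides a symplectic embedding of $K$ into $(\R^{2n},\omega_0)$.
Since $H^1(K,\R) = 0$, the image of the submanifold is again exact.
But $(\R^{2n},\omega_0)$ contains no closed exact Lagrangian submanifold \cite{gromov85}.
\end{proof}

We end by noting that the proof of Theorem~\ref{thm:rigidity} takes place in charts.
It therefore shows that the locally symplectic homeomorphisms between open subsets of $\R^{2n}$ form the smallest pseudogroup that contains the symplectic diffeomorphisms and is closed under limits of homeomorphisms.
For the same reason, the automorphism group of every topological symplectic manifold is closed in its homeomorphism group.

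\end{document}
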